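\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\scrA}{{\mathscr A}}
\newcommand{\scrD}{{\mathscr D}}
\newcommand{\scrH}{{\mathscr H}}
\newcommand{\scrK}{{\mathscr K}}
\newcommand{\scrM}{{\mathscr M}}
\newcommand{\scrO}{{\mathscr O}}
\newcommand{\scrS}{{\mathscr S}}
\newcommand{\scrHom}{{\mathscr{H}\kern -.9pt om}}
\newcommand{\scrExt}{{\mathscr{E}\kern -.9pt xt}}
\newcommand{\vt}{\vartheta}
\newcommand{\tTheta}{\widetilde{\Theta}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Sing}{\mathrm{Sing}}
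\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\length}{\mathrm{length}}

\begin{document}

\title[The topology of theta divisors]{The topology of theta divisors\\ solves the Schottky problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Theta divisor, Schottky problem, symmetric product, intersection cohomology.}
\subjclass[2020]{Primary 14H42; Secondary 14K12, 14F17, 32Q55}

\begin{abstract}
We prove that a complex principally polarized abelian variety whose theta divisor is homeomorphic to that of a Jacobian is itself a Jacobian. More generally, a normal projective variety homeomorphic to the theta divisor of a curve of genus $g\geq 4$ is again such a theta divisor, and a compact K\"ahler manifold homotopy equivalent to the $(g-1)$-st symmetric product of a curve of genus $g$ is again such a symmetric product. The proof recognizes Jacobians by a finiteness property of twisted intersection cohomology together with the vanishing of one two-torsion class on the complement of the theta divisor.
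\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Schottky problem asks how to recognize Jacobians among principally polarized abelian varieties (ppav's). Andreotti and Mayer~\cite{AM} proposed to use the singularities of the theta divisor. More recently Codogni and Kr\"amer~\cite{CK} brought in its topology: From the semicontinuity of the Euler characteristic of intersection cohomology they deduced that the Jacobian locus is an irreducible component of the closure of the locus of ppav's whose theta divisor is homeomorphic to that of a Jacobian. Both results are weak solutions, since they allow for further components. For the Andreotti-Mayer locus such components exist in all dimensions $g\geq 4$~\cite{Beauville, Debarre}. We show that for the topological type there are none, and that the topology of a Jacobian theta divisor identifies it even among all normal projective varieties. We work over the complex numbers, and homeomorphisms refer to the Euclidean topology.

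\subsection{Topological types and the Schottky problem}

By a Jacobian we mean the polarized Jacobian of a smooth connected projective curve. Our main result is the strong form of~\cite[cor.~1.9]{CK}:

\begin{thm} \label{thm:schottky}
Let $(A,\Theta)$ and $(A',\Theta')$ be ppav's whose theta divisors are homeomorphic. If one of them is a Jacobian, then so is the other. The same holds for products of Jacobians.
\end{thm}

Thus the Jacobian locus and its closure in the moduli space $\scrA_g$ are both unions of topological types. There is no assumption of genericity or simplicity, and the homeomorphism need not extend to the ambient tori. The numerical invariants of~\cite{CK} do not suffice for such a statement: There are non-Jacobian fourfolds whose theta divisor has exactly two nodes~\cite{CGS}, and these have the same singularities, Gauss degree and Euler characteristic as a general Jacobian.

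\subsection{Rigidity of theta divisors and symmetric products}

One does not have to know in advance that the given variety is a theta divisor:

\begin{thm} \label{thm:abstract}
Let $X$ be a normal projective variety which is homeomorphic to the theta divisor of a Jacobian of dimension $g\geq 4$. Then $X$ is isomorphic to the theta divisor of a Jacobian.
\end{thm}

The theta divisor of a curve $C$ of genus $g$ is resolved by the symmetric product $C_{g-1}$, and for this resolution the homotopy type is enough:

\begin{thm} \label{thm:symmetric}
Let $X$ be a compact K\"ahler manifold which is homotopy equivalent to $C_{g-1}$ for a curve $C$ of genus $g\geq 3$. Then $X\simeq C'_{g-1}$ for some curve $C'$ of genus $g$.
\end{thm}

This is a rigidity statement in the spirit of the theorem of Hirzebruch and Kodaira on projective spaces~\cite{HK}. Earlier characterizations of symmetric products and of their images in the Jacobian, such as~\cite{MPP, Schreieder}, start from a given algebraic curve on the variety. Here the curve has to be produced from topology.

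\subsection{A cohomological criterion}

All three theorems come from one criterion. Let $(A,\Theta)$ be an indecomposable ppav of dimension $g$, and let $\theta\in H^2(A,\bbZ)$ be the class of its theta divisor. The class $\theta^2/2$ is integral, and since $\theta$ vanishes away from $\Theta$, its restriction
\[
 s(A,\Theta) \;=\; (\theta^2/2)|_{A\setminus \Theta} \;\in\; H^4(A\setminus \Theta, \bbZ)
\]
is killed by two. It is zero for $g\leq 3$ because $A\setminus\Theta$ is affine. It is zero for Jacobians because their theta divisor contains a translate of $W_{g-2}$, which has class $\theta^2/2$. For a character $\chi$ of $\pi_1(A)$ let $\bbC_\chi$ be the associated local system, and put
\[
 \scrS(\Theta) \;=\; \bigl\{\, \chi: \pi_1(A)\to U(1) \;\big|\; \IH^k(\Theta, \bbC_\chi)\neq 0 \textnormal{ for some $k\neq g-1$} \,\bigr\}.
\]

\begin{thm} \label{thm:criterion}
An indecomposable ppav $(A,\Theta)$ is a Jacobian if and only if $s(A,\Theta)=0$ and the set $\scrS(\Theta)$ is finite.
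\end{thm}

On simple abelian varieties the finiteness is automatic by generic vanishing~\cite{KW, Schnell}. We have not been able to remove it in general, which is why theorem~\ref{thm:schottky} asks for a homeomorphism rather than a homotopy equivalence. The condition $s(A,\Theta)=0$ is a topological counterpart of a condition of Beilinson and Polishchuk~\cite{BP}. They suggested recognizing Jacobians by a line bundle $M$ on the smooth locus of $\Theta$ which generates the class group modulo $\Pic(A)$ and for which $M\otimes (-1)^*M$ is the canonical bundle.

\subsection{Proof of the criterion}

Meng and Popa~\cite{MePo} and Huang and Jiang~\cite{HJ} have recently shown that ppav's with $\dim \Sing(\Theta)=g-3$ are hyperelliptic Jacobians. We may therefore assume $\dim\Sing(\Theta)\leq g-4$. The vanishing of $s(A,\Theta)$ then gives a Weil divisor on $\Theta$ which is homologous to zero on $A$ but not on $\Theta$. From this divisor we reconstruct the two-parameter family of reducible intersections $\Theta\cap(\Theta+a)$ that Weil used in his proof of the Torelli theorem.

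In section~\ref{sec:vanishing} the finiteness of $\scrS(\Theta)$ is turned into a vanishing theorem for a subscheme $Z$ of the singular locus. The Weil divisor defines a twisted section $\tau$ of the dualizing sheaf of $Z$. In section~\ref{sec:translates} we show that such a section is annihilated by a two-dimensional family of translates of the theta function. In section~\ref{sec:weil} we construct $\tau$ and prove that each of these translates meets $\Theta$ in a non-integral divisor. Both steps rest on the fact that second order theta functions are even. Section~\ref{sec:reducible} leads from there to Schreieder's criterion on curve summands~\cite{Schreieder}, and the theorems are deduced in sections~\ref{sec:schottky} and~\ref{sec:rigidity}.

Two ideas are taken from elsewhere. The use of the symmetry of the convolution square in lemma~\ref{lem:swap} is that of~\cite{MePo}, see also~\cite{HJ}, where it is applied to ideals without any higher cohomology. Our ideal does have higher cohomology, and this is what carries the Weil divisor. The argument for proposition~\ref{prop:summand} follows Grushevsky and Shatsila's proof of the $\Gamma_{00}$ conjecture~\cite[sect.~3]{GS}.

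\section{A vanishing theorem} \label{sec:vanishing}

Until the end of section~\ref{sec:reducible}, let $(A,\Theta)$ be an indecomposable ppav of dimension $g\geq 4$. We take $\Theta$ to be the divisor of the Riemann theta function $\vt$ and put
\[
 n = g-1, \qquad V = H^0(A,\Omega^1_A), \qquad L=\scrO_A(\Theta).
\]
For $a\in A$, lifted to the universal cover when necessary, we write $\vt_a(x)=\vt(x-a)$, $\Theta_a=\Theta+a$ and $L_a=\scrO_A(\Theta_a)$. Sections of $L\otimes L_a$ are entire functions with the same factor of automorphy as $\vt\vt_a$. They are translates by $a/2$ of second order theta functions, hence
\begin{equation} \label{eq:parity}
 f(a-x) \;=\; f(x) \quad \textnormal{for all} \quad f\in H^0(A, L\otimes L_a).
\end{equation}
By~\cite{EL} the divisor $\Theta$ is normal with rational singularities. Let $\Sigma=\Sing(\Theta)$ and $U=\Theta\setminus\Sigma$, and fix a projective resolution $\pi:\tTheta\to\Theta$ which is an isomorphism over $U$. We trivialize $\omega_A$, so that $\omega_\Theta=L|_\Theta$. The conormal sequence and its twisted dual read
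\begin{gather}
 0\longrightarrow L^{-1}|_U \longrightarrow V\otimes\scrO_U \longrightarrow \Omega^1_U \longrightarrow 0, \label{eq:conormal} \\
 0\longrightarrow \Omega^{n-1}_U \longrightarrow V^\vee\otimes L|_U \longrightarrow L^2|_U \longrightarrow 0. \label{eq:normal}
\end{gather}
The theory of Hodge modules extends the second sequence over the singular locus. The ideal that appears is a weighted Hodge ideal in the sense of~\cite{MuPo, Olano}:

\begin{prop} \label{prop:hodge}
There are a closed subscheme $Z\subset\Theta$ supported in $\Sigma$, with ideal sheaf $I\subset\scrO_\Theta$, and a complex
\[
 \scrK \;=\; \bigl[\, V^\vee\otimes L|_\Theta \longrightarrow I\otimes L^2 \,\bigr]
\]
in degrees $0$ and $1$ which extends the surjection in~\eqref{eq:normal}, such that: \smallskip

\noindent (a) In the derived category of $A$ there is a morphism $\scrK\to R\pi_*\Omega^{n-1}_{\tTheta}$ which over $U$ is the isomorphism given by~\eqref{eq:normal}. \smallskip

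\noindent (b) For every unitary character $\chi$ and $P=\scrO_A\otimes\bbC_\chi$ we have
\[
 \dim \bbH^q(A, \scrK\otimes P) \;\leq\; \dim \IH^{n-1+q}(\Theta,\bbC_\chi).
\]
\end{prop}

\begin{proof}
Let $(\scrM,F)$ be the filtered left $\scrD_A$-module underlying the intersection complex of $\Theta$. It is the lowest weight submodule of $\scrO_A(*\Theta)/\scrO_A$~\cite{SaitoMHM}. Its Hodge filtration is contained in the filtration by pole order,
\[
 F_k\scrM \;\subseteq\; \scrO_A((k+1)\Theta)/\scrO_A,
\]
with equality away from $\Sigma$~\cite[prop.~0.9]{SaitoB}. The first nonzero step is $F_0\scrM=\pi_*\omega_{\tTheta}$, which equals $L|_\Theta$ since the singularities are rational. So $\mathrm{gr}^F_1\scrM=I\otimes L^2$ for an ideal $I\subset\scrO_\Theta$ that is trivial on $U$. We let $\scrK$ be the graded piece
\[
 \Omega_A^{g-1}\otimes \mathrm{gr}_0^F\scrM \;\longrightarrow\; \Omega_A^{g}\otimes \mathrm{gr}_1^F\scrM
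\]
of the de Rham complex, placed in degrees $0$ and $1$.

By the decomposition theorem $(\scrM,F)$ is a direct summand of the direct image of the constant Hodge module on $\tTheta$, and it is the whole direct image over $U$. Graded de Rham complexes commute with projective direct images~\cite[sect.~2.3.7 and th.~5.3.1]{SaitoMHP}, which gives (a). The twist of $\scrM$ by a unitary character is a polarizable complex Hodge module~\cite{PPS}. So its Hodge-de Rham spectral sequence degenerates, and $\bbH^q(A,\scrK\otimes P)$ is a graded piece of $\IH^{n-1+q}(\Theta,\bbC_\chi)$.
\end{proof}

\begin{cor} \label{cor:vanishing}
Let $J\subset\scrO_A$ be the ideal sheaf of $Z$. If $\scrS(\Theta)$ is finite, then there is a finite subset $F\subset A$ such that
\begin{equation} \label{eq:vanishing}
 H^i(A, J\otimes L\otimes L_c) \;=\; 0 \quad \textnormal{\em for all $i>0$ and all $c\in A\setminus F$}.
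\end{equation}
\end{cor}

\begin{proof}
Write $L\otimes L_c=L^2\otimes P$, where $P\in\Pic^0(A)$ comes from a unique unitary character $\chi$. If $P$ is nontrivial, then $L\otimes P|_\Theta$ has no higher cohomology, so for $i>0$ we get
\[
 H^i(A, J\otimes L^2\otimes P) \;\simeq\; H^i(\Theta, I\otimes L^2\otimes P) \;\simeq\; \bbH^{i+1}(A,\scrK\otimes P).
\]
The last group vanishes for $\chi\notin\scrS(\Theta)$.
\end{proof}

\section{Translates of the theta function} \label{sec:translates}

In this section $Z\subset\Theta$ can be any closed subscheme of dimension $d\geq 1$ whose ideal sheaf $J\subset\scrO_A$ satisfies~\eqref{eq:vanishing} for some finite set $F$. We do not assume it to be reduced or equidimensional. Its dualizing sheaf $\omega_Z=\scrExt^{g-d}_A(\scrO_Z,\scrO_A)$ is pure of dimension $d$, and for every line bundle $M$ Serre duality gives
\[
 H^d(Z,M)^\vee \;=\; H^0(Z,\omega_Z\otimes M^{-1}).
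\]
By a {\em top point} of $Z$ we mean the generic point $\eta$ of a component of dimension $d$. At such a point $\omega_{Z,\eta}$ and $\scrO_{Z,\eta}$ have the same length. Our goal is the following:

\begin{thm} \label{thm:translates}
For any nonzero $\tau\in H^0(Z,\omega_Z\otimes L^{-2})$, the closed subset
\[
 T \;=\; \{\, a\in A \mid \vt_a\cdot\tau = 0\,\}
\]
has dimension $\dim(T)\geq g-d-2$.
\end{thm}

We divide the proof into three lemmas, which compute the cohomology of $L_b|_Z$ for $b\notin T$. Let $m:A\times A\to A$ be the addition map.

\begin{lem} \label{lem:swap}
For all $b\in A$ and $u\in H^i(Z,L_b)$, the class
\[
 w(u) \;=\; u\boxtimes\vt_b-\vt_b\boxtimes u \;\in\; H^i(Z\times Z, L_b\boxtimes L_b)
\]
restricts to zero on the complement of $m^{-1}(F)$.
\end{lem}

\begin{proof}
Identify $m^{-1}(c)$ with $A$ via $x\mapsto (x,c-x)$. Then $L_b\boxtimes L_b$ restricts to $L\otimes L_c$, and the exchange $\iota$ of the two factors becomes $x\mapsto c-x$. So by~\eqref{eq:parity} it acts trivially on the vector bundle $m_*(L_b\boxtimes L_b)$. Consider the morphism
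\[
 (1-\iota^*)\circ \mathrm{res}: \quad Rm_*(L_b|_Z\boxtimes L_b) \;\longrightarrow\; Rm_*(L_b|_Z\boxtimes L_b|_Z).
\]
By~\eqref{eq:vanishing} and base change, $(J\otimes L_b)\boxtimes L_b$ has no higher direct images over $A\setminus F$. Over this open set the source of our morphism is therefore a sheaf in degree zero, and it is a quotient of $m_*(L_b\boxtimes L_b)$. The target has no cohomology in negative degrees, so the morphism is determined by the induced map of sheaves in degree zero. That map vanishes because it vanishes on $m_*(L_b\boxtimes L_b)$. Hence the morphism is zero over $A\setminus F$. On hypercohomology it sends $u\boxtimes\vt_b$ to $w(u)$.
\end{proof}

\begin{lem} \label{lem:low}
If the germ of $\vt_b|_Z$ is nonzero at some top point, then
\[
 H^0(Z,L_b)=\bbC\cdot\vt_b \quad \textnormal{\em and} \quad H^i(Z,L_b)=0 \quad\textnormal{\em for $0<i<d$}.
\]
\end{lem}

\begin{proof}
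Let $y$ be a general closed point on the corresponding component, and choose a finite subscheme $\zeta\subset Z$ supported at $y$ with $\vt_b|_\zeta\neq 0$. The scheme $Z$ is Cohen-Macaulay of dimension $d$ outside a closed subset of smaller dimension. As $y$ is general, the finite set $G=Z\cap(F-y)$ avoids this subset. It follows that the restriction
\[
 H^i(Z,L_b)\;\longrightarrow\; H^i(Z\setminus G,L_b)
\]
is injective for $i<d$. Now $(Z\setminus G)\times\zeta$ does not meet $m^{-1}(F)$, so for $u\in H^i(Z,L_b)$ lemma~\ref{lem:swap} gives
\[
 u|_{Z\setminus G}\otimes\vt_b|_\zeta \;=\; \vt_b|_{Z\setminus G}\otimes u|_\zeta.
\]
For $i>0$ the right hand side is zero, hence $u|_{Z\setminus G}=0$. For $i=0$ we find that $u|_{Z\setminus G}$ is a constant multiple of $\vt_b$.
\end{proof}

\begin{lem} \label{lem:top}
If $\vt_b$ is a unit at all top points, then $\dim H^d(Z,L_b)\leq 1$.
\end{lem}

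\begin{proof}
Suppose that the dual space $E=H^0(Z,\omega_Z\otimes L_b^{-1})$ is nonzero. We will embed it in $H^0(Z,L_b)$, which is a line by lemma~\ref{lem:low}. For $a\in F$ consider the cohomology with supports
\[
 H_a \;=\; H^d_{\Delta_a}(Z\times Z, L_b\boxtimes L_b), \quad\textnormal{where}\quad \Delta_a=m^{-1}(a)\cap(Z\times Z).
\]
Via $m$ this is a module over $\scrO_{A,a}$, and each of its elements is killed by a power of the maximal ideal $\mathfrak{m}_a$. For $\varphi\in E$ and $e\in H_a$ define $\langle\varphi,e\rangle\in H^0(Z,L_b)$ by forgetting the supports, projecting to the K\"unneth component $H^d(Z,L_b)\otimes H^0(Z,L_b)$, and applying $\varphi$ to the first factor.

By lemma~\ref{lem:swap}, for $u\in H^d(Z,L_b)$ the class $w(u)$ lifts to $\bigoplus_{a\in F}H_a$. Since $d>0$, its K\"unneth component of type $(d,0)$ is $u\otimes\vt_b$. So there exist $a\in F$ and $e\in H_a$ with $\langle E,e\rangle\neq 0$. After multiplying $e$ by a suitable element of $\scrO_{A,a}$ we may assume
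\begin{equation} \label{eq:socle}
 \langle E, e\rangle \;=\; \bbC\cdot\vt_b \quad\textnormal{and}\quad \langle E,\mathfrak{m}_a e\rangle \;=\; 0.
\end{equation}
We claim that the map $\varphi\mapsto\langle\varphi,e\rangle$ is then injective.

Let $\eta$ be a top point. The germ of $\langle\varphi,e\rangle$ at $\eta$ only depends on the restriction of $e$ to $Z\times\Spec\,\scrO_{Z,\eta}$. By~\eqref{eq:socle} this restriction is nonzero, so the point $\eta'=a-\eta$ lies on $Z$. Thus $\eta\mapsto\eta'$ is an involution on the set of top points. The restricted class is a local cohomology class at the single point of $\Delta_a$ over $\eta$. By excision we can multiply it by any germ $\psi$ of $\omega_Z\otimes L_b^{-1}$ at $\eta'$ and then apply the trace $H^d(Z,\omega_Z)\to\bbC$ in the first variable. This gives a $\bbC$-linear map
\[
 \kappa: \quad (\omega_Z\otimes L_b^{-1})_{\eta'} \;\longrightarrow\; (L_b|_Z)_\eta, \qquad \psi\;\mapsto\; \mathrm{tr}(\psi\cdot e),
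\]
which sends $\varphi\in E$ to the germ of $\langle\varphi,e\rangle$. The trace is linear over functions of the second variable. Let $t_1,\dots,t_g$ be local parameters on $A$ at $a$. Modulo a power of $\mathfrak{m}_a$ that kills $e$, any $h\in\scrO_{A,\eta'}$ has a finite Taylor expansion
\[
 h(x) \;\equiv\; h(a-y) + \sum_{\nu\neq 0} h_\nu(y)\cdot t^\nu(x+y) \quad\textnormal{with}\quad h_\nu\in\scrO_{A,\eta}.
\]
The second equation in~\eqref{eq:socle} now shows that $\kappa(h\varphi)=h(a-y)\,\kappa(\varphi)$ for all $\varphi\in E$. So $\kappa$ is semilinear on the submodule $N_{\eta'}$ generated by $E$. It is surjective on this submodule because $\vt_b$ is a unit at $\eta$. Hence
\[
 \length(\scrO_{Z,\eta}) \;\leq\; \length(N_{\eta'}) \;\leq\; \length(\omega_{Z,\eta'}) \;=\; \length(\scrO_{Z,\eta'}).
\]
Exchanging $\eta$ and $\eta'$ we see that equality holds, so $\kappa$ is injective on $N_{\eta'}$. A section $\varphi\in E$ with $\langle\varphi,e\rangle=0$ therefore vanishes at all top points, and then $\varphi=0$ since $\omega_Z$ is pure.
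\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:translates}]
For $b\notin T$ the section $\vt_b\tau$ is nonzero at a top point, so lemma~\ref{lem:low} applies. The Euler characteristic of $L_b|_Z$ does not depend on $b$, hence neither does $\dim H^d(Z,L_b)$ for $b\notin T$. By lemma~\ref{lem:top} this dimension is at most one. If also $-b\notin T$, then $\vt_{-b}\tau$ is a nonzero section of $\omega_Z\otimes L_b^{-1}$, so it defines an isomorphism $H^d(Z,L_b)\simeq\bbC$.

On a small affine neighborhood of $0\in A$, choose a complex $Q^0\to\cdots\to Q^d$ of free modules of finite rank that computes the cohomology of the family $L_b|_Z$ compatibly with base change. The sections $\vt_b$ and the linear forms $\vt_{-b}\tau$ depend algebraically on $b$, and as $d\geq 1$ they extend it to a complex
\[
 0\longrightarrow \scrO \longrightarrow Q^0\longrightarrow\cdots\longrightarrow Q^d\longrightarrow \scrO\longrightarrow 0.
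\]
We have just seen that this complex is exact on all fibers outside $T\cup(-T)$. It is not exact at the origin, where the last map vanishes because $Z\subset\Theta$. Localizing at a generic point of the support of its cohomology, we get a free complex of length $d+2$ over a regular local ring whose cohomology is nonzero and of finite length. By the acyclicity lemma~\cite[lemme~1.8]{PS} this ring has dimension at most $d+2$. So $T\cup(-T)$ has codimension at most $d+2$.
\end{proof}

\section{Weil divisors on theta divisors} \label{sec:weil}

We now assume $\dim(\Sigma)\leq g-4$ and return to the subscheme $Z$ of proposition~\ref{prop:hodge}. Let $D$ be a Weil divisor on $\Theta$ whose class in $H^4(A,\bbQ)$ is zero, and let
\[
 \xi \;=\; c_1(\scrO_U(D)) \;\in\; H^1(U,\Omega^1_U).
\]
If $f_i$ are local equations for $D$ on an affine open cover of $U$, then $\xi$ is represented by the cocycle $d\log(f_i/f_j)$. Put $\scrH=\scrH^3_\Sigma(\scrO_\Theta)$. Since $\Theta$ is Cohen-Macaulay and $\Sigma$ has codimension at least three in it, for any line bundle $M$ on $\Theta$ we have $H^i(U,M)=H^i(\Theta,M)$ for $i\leq 1$ and an exact sequence
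\begin{equation} \label{eq:local}
 0\longrightarrow H^2(\Theta,M)\longrightarrow H^2(U,M)\longrightarrow H^0(\Theta,\scrH\otimes M).
\end{equation}
We will use that the product with $d\vt$ embeds $\Omega^p_U$ in $\bigwedge^{p+1}V\otimes L|_U$ as the subbundle of forms whose product with $d\vt$ is zero.

\begin{lem} \label{lem:gysin}
We have $d\vt\wedge\xi=0$ in $H^1(U,\bigwedge^2V\otimes L)$. If $\xi$ is the restriction of a class in $H^1(A,\Omega^1_A)$, then $\xi=0$.
\end{lem}

\begin{proof}
On $A^\circ=A\setminus\Sigma$ the residue sequence $0\to\Omega^2_{A}\to\Omega_A^2(\log\Theta)\to\Omega^1_U\to 0$ maps to the sequence $0\to\Omega^2_A\to\Omega^2_A\otimes L\to\Omega^2_A\otimes L|_U\to 0$. So the Gysin map factors as
\[
 H^1(U,\Omega^1_U) \xrightarrow{\;d\vt\wedge\;} H^1(U,\textstyle\bigwedge^2V\otimes L) \longrightarrow H^2(A^\circ,\Omega^2_A) \;=\; H^2(A,\Omega^2_A).
\]
The second arrow is injective because $H^1(A^\circ,L)=H^1(A,L)=0$. The Gysin image of $\xi$ is the class of $D$ on $A$, which gives the first claim. On the restriction of a class $\alpha\in H^1(A,\Omega_A^1)$ the Gysin map gives $\theta\cup\alpha$, so the second claim follows from the hard Lefschetz theorem.
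\end{proof}

In particular there are regular local sections $\Psi_i$ of $\bigwedge^2V\otimes L|_U$ with
\begin{equation} \label{eq:psi}
 \Psi_i-\Psi_j \;=\; d\vt\wedge d\log(f_i/f_j).
\end{equation}
Let $\partial\xi\in H^2(U,L^{-1})$ be the image of $\xi$ under the boundary map of~\eqref{eq:conormal}, and let $\tau\in H^0(\Theta,\scrH\otimes L^{-1})$ be the image of $\partial\xi$ in~\eqref{eq:local}. This section vanishes wherever $D$ is Cartier.

\begin{prop} \label{prop:tau}
(a) If $\xi\neq 0$, then $\tau\neq 0$. \smallskip

\noindent (b) The section $\tau$ is killed by the ideal $I$. So if $\tau\neq 0$, then $\dim(Z)=g-4$ and $\tau\in H^0(Z,\omega_Z\otimes L^{-2})$. \smallskip

\noindent (c) If $\vt_a\tau=0$ for some $a\neq 0$, then $\vt_a\xi=0$ in $H^1(U,\Omega^1_U\otimes L_a)$.
\end{prop}

\begin{proof}
(a) As $g\geq 4$ we have $H^2(\Theta,L^{-1})=0$. So $\tau=0$ implies $\partial\xi=0$, and then $\xi$ comes from $V\otimes H^1(U,\scrO_U)=H^1(A,\Omega^1_A)$. Now apply lemma~\ref{lem:gysin}.

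\smallskip

(b) Let $\Theta^\circ\subset\Theta$ be an affine open subset on which we trivialize $L$, and let $f$ be a section of $I$ on it. Then $f$ defines a class in $\bbH^1(\Theta^\circ,\scrK)$, hence by proposition~\ref{prop:hodge}(a) a class
\[
 \beta\;\in\; H^1(\pi^{-1}(\Theta^\circ),\Omega^{n-1}_{\tTheta}).
\]
Over $U$ this is $\pm f\varepsilon$, where $\varepsilon$ is the extension class of~\eqref{eq:normal}. Since~\eqref{eq:conormal} and~\eqref{eq:normal} are dual to each other, we have $\varepsilon\cup\xi=\pm\partial\xi$. But the cup product of $\beta$ with the class of the strict transform of $D$ lies in $H^2(\pi^{-1}(\Theta^\circ),\omega_{\tTheta})$, which is zero by Grauert-Riemenschneider vanishing. Thus $f\cdot\partial\xi=0$ on $U\cap\Theta^\circ$, and $f\tau=0$. For the second statement note that
\[
 \scrHom(\scrO_Z,\scrH) \;=\; \scrExt^3_\Theta(\scrO_Z,\scrO_\Theta) \;=\; \scrExt^4_A(\scrO_Z,\scrO_A)\otimes L^{-1}.
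\]

(c) For $a\neq 0$ the bundle $L_a\otimes L^{-1}$ has no cohomology on $A$, and therefore
\[
 H^2(\Theta,L_a\otimes L^{-1}) \;=\; H^1(\Theta,L_a) \;=\; 0.
\]
By the first vanishing $\vt_a\tau=0$ implies $\partial(\vt_a\xi)=0$. So $\vt_a\xi$ comes from $V\otimes H^1(U,L_a)$, which is zero by the second.
\end{proof}

Part (c) says that $\scrO_U(D)$ has a meromorphic connection with a simple pole along $\Theta_a$. Parity will force this connection to be logarithmic, with a residue that is locally constant and odd. This is impossible if the polar divisor is integral:

\begin{prop} \label{prop:nonintegral}
If $\xi\neq 0$ but $\vt_a\xi=0$ for some $a\neq 0$, then the scheme $W=\Theta\cap\Theta_a$ is not integral.
\end{prop}

\begin{proof}
Suppose that $W$ is integral. The reflection $\rho(x)=a-x$ preserves $W$ and exchanges $\vt$ with $\vt_a$. Since $H^1(A,L_a)=0$, every section of $L\otimes L_a$ on $U$ extends to $A$. So by~\eqref{eq:parity} we have, as an equality of forms on $A$ along $W$,
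\begin{equation} \label{eq:sign}
 \rho^*\Phi \;=\; (-1)^p\,\Phi \quad\textnormal{for all}\quad \Phi\in\textstyle\bigwedge^pV\otimes H^0(U,L\otimes L_a).
\end{equation}
By assumption there are regular local sections $\alpha_i$ of $\Omega^1_U\otimes L_a$ such that $\alpha_i-\alpha_j=\vt_a\, d\log(f_i/f_j)$. In view of~\eqref{eq:psi} the expressions
\[
 \Phi \;=\; d\vt\wedge\alpha_i-\vt_a\Psi_i
\]
glue to an element of $\bigwedge^2V\otimes H^0(U,L\otimes L_a)$. Along $W$ we have $d\vt\wedge\Phi=0$, hence also $d\vt_a\wedge\Phi=0$ by~\eqref{eq:sign}. As $W$ is reduced, the forms $d\vt$ and $d\vt_a$ are independent at its general point. It follows that
\[
 \Phi|_W \;=\; r\cdot d\vt\wedge d\vt_a
\]
for a rational function $r$ on $W$, and~\eqref{eq:sign} shows that $\rho^*r=-r$.

Near a general point of $W$ we can thus write $\alpha_i=\tilde r\,d\vt_a+\vt_a\beta$, with a holomorphic function $\tilde r$ on $U$ extending $r$ and a holomorphic form $\beta$. The curvature $R=d(\alpha_i/\vt_a)$ does not depend on $i$, it is regular on $U\setminus W$, and near our point it equals $d\tilde r\wedge d\vt_a/\vt_a+d\beta$. So it has at most a simple pole along $W$, and
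\[
 \Phi' \;=\; \vt_a\cdot d\vt\wedge R \;\in\; \textstyle\bigwedge^3V\otimes H^0(U,L\otimes L_a)
 \quad\textnormal{satisfies}\quad
 \Phi'|_W \;=\; d\vt\wedge dr\wedge d\vt_a.
\]
The last expression is invariant under $\rho$, whereas by~\eqref{eq:sign} it changes sign. Hence it vanishes, which means that $dr=0$ on $W$. Since $W$ is irreducible the function $r$ is constant, and since it is odd it is zero. Then all forms $\alpha_i/\vt_a$ are regular, so $\xi=0$. This is a contradiction.
\end{proof}

For $g=4$ we will need another consequence of parity. Let $\sigma=-\mathrm{id}_A$.

\begin{lem} \label{lem:invariant}
If $\sigma^*D=D$, then $\xi=0$.
\end{lem}

\begin{proof}
By~\eqref{eq:psi} the forms $\Psi_i-d\vt\wedge d\log f_i$ glue to a rational section $\Psi$ of $\bigwedge^2V\otimes L|_U$. If $D$ is invariant, then $\sigma^*\Psi-\Psi$ is regular. After adding half of it to all $\Psi_i$ we may assume $\sigma^*\Psi=\Psi$. Then $d\vt\wedge\Psi=d\vt\wedge\Psi_i$ is an invariant element of $\bigwedge^3V\otimes H^0(U,L^2)$. But $\sigma$ acts by $-1$ on this space by~\eqref{eq:parity}. So $d\vt\wedge\Psi_i=0$, which means that $\Psi_i=d\vt\wedge\beta_i$ for regular one-forms $\beta_i$. Now~\eqref{eq:psi} shows that $\xi=0$.
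\end{proof}

\section{Reducible intersections of translates} \label{sec:reducible}

Schreieder~\cite[th.~1]{Schreieder} has shown that an indecomposable ppav is a Jacobian if its theta divisor is the sum of a curve and a subvariety of dimension $g-2$. We use this as follows:

\begin{prop} \label{prop:summand}
Suppose that $\Theta\cap\Theta_a$ is not integral for all nonzero points $a$ on an irreducible surface in $A$. Then $(A,\Theta)$ is a Jacobian, or $\Theta$ contains a prime divisor which is stable under an abelian subvariety of dimension at least two.
\end{prop}

\begin{proof}
Put $P_b=L_b\otimes L^{-1}$. Since $H^1(\tTheta,\scrO)=H^1(A,\scrO)$, the map $\Pic^0(A)\to\Pic^0(\tTheta)$ is onto, so the group $\Cl(\Theta)/\Pic^0(A)$ is countable. For each $a\neq 0$ on the surface, write the Cartier divisor $\Theta_a|_\Theta$ as a sum of two nonzero effective Weil divisors. On a Zariski dense subset of the surface the first summand has a constant class modulo $\Pic^0(A)$. Fix a point $a$ in this subset, with decomposition $\Theta_a|_\Theta=D+D'$, and consider the closed subsets
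\begin{align*}
 S &\;=\; \{\,b\in A\mid H^0(\Theta,\scrO_\Theta(D)\otimes P_b)\neq 0\,\}, \\
 S' &\;=\; \{\,b\in A\mid H^0(\Theta,\scrO_\Theta(D')\otimes P_b)\neq 0\,\}.
\end{align*}
Then $a+S+S'$ contains the surface. Replacing $S$ and $S'$ by suitable components, we may assume that they are irreducible with $\dim(S)+\dim(S')\geq 2$.

For $b\in S$ and $b'\in S'$ choose effective divisors $D_b$ and $D'_{b'}$ in the corresponding linear systems. Their sum is the divisor of a section of $L_c|_\Theta$ for $c=a+b+b'$. For $c\neq 0$ the only such section is $\vt_c$ up to a scalar. So in any case $D_b\subset\Theta_c$, and every component $Y$ of $D_b$ satisfies
\[
 Y-S' \;\subseteq\; \Theta_{a+b}.
\]
Assume that $(A,\Theta)$ is not a Jacobian. Then $\dim(Y-\Gamma)=g-2$ for every irreducible curve $\Gamma\subset S'$, by Schreieder's theorem. Hence $Y$ is stable under the abelian subvariety $B$ generated by $S'-S'$. If $\dim(S')\geq 2$ we are done, and by symmetry also if $\dim(S)\geq 2$.

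It remains to exclude that both $S$ and $S'$ are curves. The divisors $D_b$ for $b\in S$ have the same degree, and they are pairwise distinct because $\Pic^0(A)\to\Cl(\Theta)$ is injective. So they involve infinitely many prime divisors, whose union is dense in $\Theta$. All of these are stable under $B\neq 0$. Then so is $\Theta$, which contradicts its ampleness.
\end{proof}

The second alternative can be seen in intersection cohomology:

\begin{prop} \label{prop:stable}
If $\Theta$ contains a prime divisor $Y$ which is stable under an abelian subvariety of dimension at least two, then $\scrS(\Theta)$ is infinite.
\end{prop}

\begin{proof}
Let $B$ be the connected stabilizer of $Y$ and $q:A\to \bar A=A/B$ the quotient map. Put $b=\dim(B)\geq 2$ and $k=g-b$. Then $\bar Y=q(Y)$ has dimension $k-2$ and finite stabilizer. Let $\delta_\Theta$ be the perverse intersection complex. The fiber of $\Theta$ over a point $y\in\bar Y$ is a translate $B_y$ of $B$. The pullback
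\[
 H^{2b}(B_y,\bbC)\;\longrightarrow\; H^{2b}(\pi^{-1}(B_y),\bbC)
\]
is nonzero, and it factors over $\bbH^{2b-n}(B_y,\delta_\Theta)$. So by the decomposition theorem~\cite{BBD} the complex $Rq_*\delta_\Theta$ has a direct summand $M[-j]$, with $M$ a simple perverse sheaf, such that $\scrH^{2b-n-j}(M)\neq 0$ at a general point of $\bar Y$.

If the support of $M$ is strictly bigger than $\bar Y$, then the support condition for intersection complexes gives $2b-n-j<2-k$, that is, $j\geq b$. But $\Theta$ is irreducible and not stable under $B$, so its fibers have dimension $b-1$ outside a closed subset of $\bar A$ of dimension at most $k-2$. Outside this subset the direct image has no perverse cohomology in degrees $j\geq b$~\cite[4.2.4]{BBD}, a contradiction. Hence $M$ has support $\bar Y$ and $j=b-1>0$.

The characteristic cycle of $M$ contains the conormal variety to $\bar Y$. This has positive degree because the stabilizer of $\bar Y$ is finite, and all other components have nonnegative degree~\cite[prop.~1.6]{CK}. So $M$ has positive Euler characteristic~\cite{FK}. By generic vanishing~\cite{KW,Schnell} we get $H^0(\bar A,M\otimes\bbC_\chi)\neq 0$ for infinitely many unitary characters $\chi$ of $\pi_1(\bar A)$. For all of these $\IH^{n+j}(\Theta,q^*\bbC_\chi)\neq 0$.
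\end{proof}

\section{Application to the Schottky problem} \label{sec:schottky}

We first translate the vanishing of $s(A,\Theta)$ into the setting of section~\ref{sec:weil}. By the exact sequence
\[
 H_{2g-4}(\Theta,\bbZ) \;=\; H^4(A,A\setminus\Theta;\bbZ)\longrightarrow H^4(A,\bbZ)\longrightarrow H^4(A\setminus\Theta,\bbZ),
\]
it says that $\theta^2/2$ is Poincar\'e dual to a homology class on $\Theta$.

\begin{lem} \label{lem:divisor}
Let $(A,\Theta)$ be an indecomposable ppav with $g\geq 4$, $\dim(\Sigma)\leq g-4$ and $s(A,\Theta)=0$. Then there is a Weil divisor $D$ on $\Theta$ whose class is zero in $H^4(A,\bbQ)$ but nonzero in $H^1(U,\Omega^1_U)$.
\end{lem}

\begin{proof}
For dimension reasons $H_{2g-4}(\Theta,\bbZ)=H^2(U,\bbZ)$. Let $x$ be a class in this group that maps to $\theta^2/2$. Then $\eta=2x-\theta|_U$ maps to zero in $H^4(A,\bbZ)$. Cutting $\Theta$ with $g-3$ general very ample divisors on $A$, we obtain a smooth projective surface $S\subset U$. By the Lefschetz theorem $H^2(A,\bbZ)\to H^2(S,\bbZ)$ is injective with torsion-free cokernel. So $H^2(S,\bbZ)$ is torsion-free and $\theta|_S$ is not divisible by two. Therefore $\eta|_S\neq 0$ in $H^2(S,\bbQ)$.

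Since $\Sigma$ has codimension at least three in $\Theta$, we have $H^2(U,\bbQ)=\IH^2(\Theta,\bbQ)$, and so $\eta$ extends to a rational class on $\tTheta$. The singularities being rational, the map $H^2(A,\scrO)\to H^2(\tTheta,\scrO)$ is bijective. Hence $H^2(\tTheta,\bbQ)$ is spanned by $H^2(A,\bbQ)$ and by divisor classes. Write $\eta=\alpha|_U+[D_0]$ with $\alpha\in H^2(A,\bbQ)$ and a $\bbQ$-divisor $D_0$. Then $\theta\cup\alpha$ is the class of $-D_0$ on $A$, so $\alpha$ has type $(1,1)$ by the hard Lefschetz theorem. Thus a positive multiple of $\eta$ is the class of a Weil divisor $D$. Its class in $H^1(U,\Omega^1_U)$ is nonzero, as one sees by restricting to $S$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:criterion}]
For the Jacobian of a curve $C$ we know that $s(A,\Theta)=0$. Furthermore $\IH^\bullet(\Theta,\bbC_\chi)$ is a direct summand of $H^\bullet(C_{g-1},\bbC_\chi)$, which in turn is a direct summand of $H^\bullet(C,\bbC_\chi)^{\otimes(g-1)}$. For $\chi\neq 1$ this is concentrated in degree $g-1$. So $\scrS(\Theta)\subseteq\{1\}$.

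Conversely, assume that $s(A,\Theta)=0$ and $\scrS(\Theta)$ is finite. All indecomposable ppav's of dimension $g\leq 3$ are Jacobians, so let $g\geq 4$. As $\Theta$ is normal we have $\dim(\Sigma)\leq g-3$, and in case of equality $(A,\Theta)$ is a hyperelliptic Jacobian by~\cite{MePo,HJ}. So we may assume $\dim(\Sigma)\leq g-4$. Take $D$ as in lemma~\ref{lem:divisor}, with its class $\xi\neq 0$.

\smallskip

Suppose first that $g\geq 5$. By corollary~\ref{cor:vanishing} and proposition~\ref{prop:tau} we can apply theorem~\ref{thm:translates} with $d=g-4$. It gives a surface of points $a\in A$ with $\vt_a\tau=0$. For all nonzero points on this surface $\Theta\cap\Theta_a$ is not integral, by propositions~\ref{prop:tau}(c) and~\ref{prop:nonintegral}. Hence $(A,\Theta)$ is a Jacobian by propositions~\ref{prop:summand} and~\ref{prop:stable}.

\smallskip

Now let $g=4$, and suppose that $(A,\Theta)$ is not a Jacobian. We recall why all singular points of $\Theta$ are then nodes fixed by $\sigma$. Singular points are defined by five equations in the universal abelian fourfold, so an isolated one persists along a divisor in $\scrA_4$. By~\cite{Beauville} the locus of singular theta divisors has only one component besides the closure of the Jacobian locus, and its general member has a single singular point, necessarily fixed by $\sigma$. So all points of $\Sigma$ are fixed by $\sigma$. They are double points, since isolated singularities have multiplicity at most $(g+1)/2$~\cite[th.~I]{MuPo}. Finally, if the Hessian were degenerate at such a point, then $(A,\Theta)$ would be a Jacobian by~\cite{GSM}.

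At a fixed node $\sigma$ acts trivially on the projectivized tangent cone, hence on the local class group. So $D-\sigma^*D$ is Cartier, and proposition~\ref{prop:tau}(a) applied to this divisor gives $\sigma^*\xi=\xi$. Then lemma~\ref{lem:invariant} applied to $D+\sigma^*D$ gives $2\xi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:schottky}]
Let $h:\Theta\to\Theta'$ be a homeomorphism, where $(A',\Theta')$ is a product of Jacobians. Write both ppav's as products of indecomposable factors $(A_i,\Theta_i)$ and $(A'_i,\Theta'_i)$. The irreducible components of $\Theta$ are the divisors
\[
 Y_i \;=\; \Theta_i\times\textstyle\prod_{j\neq i}A_j,
\]
and similarly for $\Theta'$. Homeomorphisms preserve irreducible components~\cite[appendix]{GL}, so the number of factors is the same and we may assume $h(Y_i)=Y'_i$. It remains to show that each $(A_i,\Theta_i)$ is a Jacobian, and for this we may assume $g\geq 4$.

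By the Lefschetz theorem $h$ induces an isomorphism $H_1(A,\bbZ)\simeq H_1(A',\bbZ)$. Since tori are aspherical, there is an isomorphism of real tori $f:A\to A'$ whose restriction to $\Theta$ is homotopic to $h$ as a map to $A'$. The classes $\theta_i=[Y_i]$ and $\theta'_i=[Y'_i]$ therefore satisfy $f^*\theta'_i=\pm\theta_i$. Now $(\theta_i')^2/2$ is dual to a homology class on $Y'_i$. So $\theta_i^2/2$ is dual to a homology class on $Y_i$. It thus vanishes on $A\setminus Y_i$, and we get $s(A_i,\Theta_i)=0$.

The radical of the alternating form $\theta_i$ on $H_1(A,\bbZ)$ is $\bigoplus_{j\neq i}H_1(A_j,\bbZ)$. Hence $\dim(A_i)=\dim(A_i')$, and $f$ identifies the characters pulled back from $A_i$ with those pulled back from $A'_i$. For such a character
\[
 \IH^\bullet(Y_i,\bbC_\chi) \;=\; \IH^\bullet(\Theta_i,\bbC_\chi)\otimes H^\bullet\bigl(\textstyle\prod_{j\neq i}A_j,\bbC\bigr).
\]
By the topological invariance of the intersection complex~\cite[sect.~4]{GM}, the left hand side is the same for $Y_i$ and $Y_i'$. Comparing Poincar\'e polynomials we find that $\scrS(\Theta_i)$ corresponds to $\scrS(\Theta'_i)\subseteq\{1\}$. So theorem~\ref{thm:criterion} applies.
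\end{proof}

\section{Topological rigidity} \label{sec:rigidity}

Let $(J,\Theta_C)$ be the Jacobian of a curve $C$ of genus $g\geq 3$. If $X$ is a compact K\"ahler manifold or a normal projective variety, then $\Pic^0(X)$ is a compact complex torus. The Albanese morphism $\alpha:X\to A$ to its dual induces an isomorphism on $H^1(-,\bbZ)$.

\begin{lem} \label{lem:albanese}
If $X$ is homotopy equivalent to $\Theta_C$ or to $C_{g-1}$, then $\alpha$ has degree one onto an irreducible divisor $\Theta\subset A$. This divisor is a principal polarization with $s(A,\Theta)=0$.
\end{lem}

\begin{proof}
As above there is an isomorphism of real tori $f:A\to J$ such that $f\circ\alpha$ is homotopic to the given homotopy equivalence followed by the natural map to $J$. Hence $\alpha_*[X]$ is dual to $\theta=\pm f^*[\Theta_C]$. This class is nonzero and primitive, so $\Theta=\alpha(X)$ is a divisor of class $\theta$ and $\alpha$ has degree one onto it. An effective divisor with $\theta^g=\pm g!$ is a principal polarization. Finally, $[\Theta_C]^2/2$ is dual to the image of the class of $C_{g-2}\subset C_{g-1}$. So $\theta^2/2$ is dual to the image of a homology class on $X$.
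\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:abstract}]
For $g\geq 4$ the Lefschetz theorem gives $H^2(\Theta_C,\bbQ)=H^2(J,\bbQ)$, so $\alpha^*:H^2(A,\bbQ)\to H^2(X,\bbQ)$ is onto. In particular an ample class on $X$ comes from $A$, and $\alpha$ contracts no curve. By lemma~\ref{lem:albanese} it is then a finite birational morphism onto the normal variety $\Theta$, hence an isomorphism. Now apply theorem~\ref{thm:schottky}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:symmetric}]
By lemma~\ref{lem:albanese} the K\"ahler manifold $X$ is Moishezon, hence projective, and $\alpha:X\to\Theta$ is a resolution. So $\IH^\bullet(\Theta,\bbC_\chi)$ is a direct summand of $H^\bullet(X,\bbC_\chi)$. For $\chi\neq 1$ this is concentrated in degree $g-1$ by homotopy invariance. Theorem~\ref{thm:criterion} now shows that $(A,\Theta)$ is the Jacobian of a curve $C'$, and after a translation we may assume that $\Theta$ is symmetric.

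It remains to compare $X$ with the crepant resolution $Y=C'_{g-1}\to\Theta$. We use the following facts, see~\cite[sect.~2]{BP}. We have $\NS(Y)_\bbQ=\NS(A)_\bbQ\oplus\bbQ x$ with an ample class $x$. If $C'$ is not hyperelliptic, then $Y\to\Theta$ has no exceptional divisor, and $\sigma$ acts on divisor classes by $x\mapsto -x$ modulo $\NS(A)$. If $C'$ is hyperelliptic, there is exactly one exceptional divisor $E$. It lies over a subvariety of codimension two in $\Theta$, and its class is $-2x$ modulo $\NS(A)$.

In the hyperelliptic case, over the generic point of this subvariety $Y$ is the minimal resolution of a surface singularity. So $E$ also appears on $X$. On any resolution of $\Theta$, the number of exceptional divisors is the Picard number minus the rank of $\Cl(\Theta)/\Pic^0(A)$. Since $b_2(X)=b_2(A)+1$, the Picard number of $X$ is at most that of $Y$. Hence in both cases $X$ and $Y$ have the same exceptional divisors, and the birational map $X\dashrightarrow Y$ is an isomorphism in codimension one.

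Let $H$ be an ample divisor on $X$, and let $cx$ be the class of its transform on $Y$ modulo $\NS(A)_\bbQ$. If $c=0$, then $\alpha$ is finite, so $\Theta$ is smooth and $X\simeq\Theta\simeq Y$. If $c<0$ and $C'$ is hyperelliptic, then the exceptional divisor $E$ is $\alpha$-ample, contrary to the negativity lemma. If $c<0$ and $C'$ is not hyperelliptic, we replace $\alpha$ by $\sigma\circ\alpha$, which changes the sign of $c$. So we may assume $c>0$. Then $H$ is ample over $\Theta$ on both models, and
\[
 X \;\simeq\; \mathrm{Proj}_\Theta\,\bigoplus_{k\geq 0}\alpha_*\scrO_X(kH) \;\simeq\; Y. \qedhere
\]
\end{proof}

\end{document}
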